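\documentclass[10pt,leqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Modd}{\operatorname{Mod}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\hG}{\widehat{\Gamma}}
\newcommand{\bs}{\mathbin{\natural}}

\begin{document}
\title[A stable classification of Lefschetz fibrations]{A stable classification of Lefschetz fibrations with prescribed fundamental group and spin structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

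\begin{abstract}
We show that two Lefschetz fibrations over the disk with the same boundary become isomorphic after a common extension, preserving the fundamental group and the spin structure, exactly when they are bordant. To this end, we identify the stable relations among admissible Dehn twists with a unitary bordism group. We give applications to Stein fillings and to closed symplectic $4$-manifolds.
\end{abstract}
\maketitle

\section{Introduction}

The fundamental group and the $w_2$-type of an oriented $4$-manifold are both recorded by the fundamental group $Q$ of its frame bundle, together with the central element $z$ given by a full rotation of a frame. If the manifold is a Lefschetz fibration over the disk, its fiber inherits a \emph{$Q$-structure}, and its monodromy is a word in \emph{admissible} Dehn twists, which preserve this structure. For $Q=\langle z\rangle=\Z/2$, a $Q$-structure is a spin structure and its stabilizer is a spin mapping class group; see Stipsicz \cite{stip}.

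In high genus, spin mapping class groups are generated by admissible twists, by work of Salter \cite{salt}, Calderon--Salter \cite{cs} and Hamenst\"adt \cite{ham}. Bianchi \cite{bia} recently found a complete set of relations in the even case, with a view to their $4$-dimensional meaning and to Rokhlin's theorem.

For $Q=1$, the passage from relations to $4$-manifolds was made by Auroux \cite{aur1}, who used a presentation of the mapping class group to classify Lefschetz fibrations with a section up to fiber sum with a universal fibration (see also \cite{ehkt}). He deduced that two Stein fillings of a contact manifold with the same Euler characteristic and signature become equivalent after attaching a common cobordism \cite[Theorem 6.1]{aur2}. These stabilizations add a generating set of the whole mapping class group, so they destroy both the fundamental group and the spin structure. By contrast, Kreck's stable classification of smooth $4$-manifolds \cite{kreck} preserves both, and its invariant is a bordism class.

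Our main result is the analogue of Kreck's theorem for Lefschetz fibrations. There is no restriction on the fundamental group. Write $\Omega^U_n(Q)$ for the bordism group of closed stably almost complex $n$-manifolds with a $Q$-structure, and $W(w)$ for the Lefschetz fibration over the disk defined by a positive word $w$.

\begin{theorem*}[see Theorem \ref{thm:main}]
Let $w_0,w_1$ be factorizations of the same mapping class into positive admissible twists, on a surface $\Sigma$ with boundary and with a $Q$-structure. The following are equivalent:
\begin{enumerate}
\item $W(w_0)\cup-W(w_1)$ is zero in $\Omega_4^U(Q)$;
\item the $Q$-structure extends to a surface $\Sigma'\supset\Sigma$ carrying a positive admissible word $u$ such that $w_0u$ and $w_1u$ are Hurwitz equivalent.
\end{enumerate}
If $Q=\pi_1\Fr W(w_i)$ for $i=0,1$, then one can also arrange that $Q=\pi_1\Fr W(w_iu)$.
\end{theorem*}

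Every element of $\Omega_4^U(Q)$ occurs as the obstruction for some pair of words. The theorem applies to Stein fillings (Corollary \ref{cor:stein}) and to Lefschetz pencils on closed manifolds with any fundamental group (Theorem \ref{thm:closed}). Here is a special case.

\begin{corollary*}[see Corollary \ref{cor:spin}]
Let $X_0,X_1$ be closed, simply connected, spin, integral symplectic $4$-manifolds with the same $(c_1^2,\,c_2,\,c_1\cdot[\omega],\,[\omega]^2)$. There is a symplectic manifold $Z$ such that suitable symplectic sums of $Z$ with $X_0$ and with $X_1$ are diffeomorphic, simply connected and spin.
\end{corollary*}

Auroux's method needs a finite presentation, which is not available for general $Q$. We replace it by an exact sequence
\[
0\longrightarrow\Omega_4^U(Q)\longrightarrow\hG\longrightarrow\Gamma\longrightarrow\Omega_3^U(Q)\longrightarrow0 ,
\]
where $\Gamma$ is the stable mapping class group of surfaces with a $Q$-structure, and $\hG$ is generated by the admissible twists subject only to the conjugation relations (Theorem \ref{thm:seq}). For $Q=1$ the relations among twists were determined by Gervais \cite{ger}. The sequence is modelled on the Steinberg sequence of algebraic $K$-theory.

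In Section \ref{sec:surf} we show that $\Gamma$ is abelian modulo admissible twists. In Section \ref{sec:bord} we realize the kernel of $\hG\to\Gamma$ as the second homotopy group of a cell complex, and compute it using the Madsen--Weiss theorem of Galatius and Randal-Williams \cite{grw}, which requires no homological stability. Pontryagin--Thom maps for nodal curves were used earlier by Ebert and Giansiracusa \cite{eg}. In Section \ref{sec:pos} we pass to positive words, and in Section \ref{sec:closed} to closed manifolds.

Our argument gives no bound on the size of the stabilization, and in general it increases the genus. For even spin structures in genus at least $9$, we show that fiber sums with one universal fibration suffice (Theorem \ref{thm:fixed}).

\section{Mapping class groups of $Q$-surfaces}\label{sec:surf}

In this section, we introduce $Q$-structures and prove the facts about curves that we need. Throughout, $Q$ is a countable group, $z\in Q$ is central with $z^2=1$ (possibly $z=1$), and $G:=Q/\langle z\rangle$.

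\subsection{$Q$-structures}

\begin{definition}
A \emph{$Q$-structure} on an oriented vector bundle $\xi$ of rank at least $2$ is a principal $Q$-bundle over the oriented frame bundle $\Fr\xi$, whose holonomy along a full rotation of a frame in a plane is $z$. A \emph{$Q$-surface} is a compact connected oriented surface with a $Q$-structure on its tangent bundle. It has nonempty boundary unless we call it closed.
\end{definition}

Since $z^2=1$, the $Q$-structures on $\xi$ and on $\xi\oplus\mathbb R$ correspond. A $Q$-structure determines a $G$-cover of the base. A spin structure induces a $Q$-structure through $\Z/2\to\langle z\rangle$, and all other $Q$-structures are obtained from this one by twisting with a principal $Q$-bundle on the base. A connected oriented $4$-manifold $X$ has a canonical structure with $Q=\pi_1\Fr X$, given by the universal cover of $\Fr X$.

\begin{example}\label{ex:spin}
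Let $Q=\langle z\rangle=\Z/2$. A spin structure on a complex bundle is a square root $x$ of its determinant, so $\Omega_n^U(Q)\cong\Omega_n^{Spin}(\C P^\infty)$ for $n\le4$. This group is zero for $n=3$, and for $n=4$ it is mapped isomorphically onto $\Z^2$ by $(\sigma/16,x^2/2)$; see \cite{stong}. As $4x^2=2c_2+3\sigma$, we obtain an isomorphism $(c_2,\sigma)\colon\Omega_4^U(Q)\to4\Z\oplus16\Z$.
\end{example}

\subsection{Operations on curves and surfaces}

Curves are simple and closed. The \emph{holonomy} $\lambda(c)\in Q$ of an oriented curve is the holonomy along its tangent framing, defined up to conjugacy. We call $c$ \emph{admissible} if it is nonseparating and $\lambda(c)=1$, and \emph{neutral} if $\lambda(c)=z$. The boundary of a disk is neutral.

Where the $G$-cover is trivial, the structure is induced by a spin structure and the usual rules apply. In particular, if $a,b,c$ bound a pair of pants and $\lambda(a),\lambda(b)\in\langle z\rangle$, then
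\begin{equation}\label{eq:pants}
\lambda(a)\lambda(b)\lambda(c)=z .
\end{equation}
We use this when $c$ is the \emph{arc sum} of disjoint curves $a$ and $b$ along an arc joining them.

A \emph{block} is a $Q$-surface with one boundary component, along which the structure is identified with that of a disk. Blocks can be added by boundary sum $\bs$. Let $O$ be the genus one block induced by the odd spin structure. All its nonseparating curves are admissible.

Take a planar disk with the structure induced by its framing, remove two smaller disks (the \emph{feet}), and join their boundaries by a tube. Fix an extension of the structure over the tube that comes from a spin structure. Changing the gluing by $x\in Q$ gives a block $H(x)$. The meridian of the tube is neutral, and a curve running once through the tube has holonomy $x$ modulo $z$. Note that $H(1)\bs H(1)\cong O\bs O$.

\begin{lemma}\label{lem:double}
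Every $Q$-surface $\Sigma$ embeds in a sum $D(\Sigma)$ of blocks $H(x)$, which is obtained from $\Sigma$ by attaching $1$-handles. The quotient of $\pi_1D(\Sigma)$ by the meridians is $\pi_1\Sigma$.
\end{lemma}

\begin{proof}
Give the handlebody $\Sigma\times[0,1]$ the product structure. Let $D(\Sigma)$ be its boundary minus a disk in $\Sigma\times\{0\}$, and identify $\Sigma$ with $\Sigma\times\{1\}$. A complete system of meridians consists of neutral curves. Cutting along them leaves a planar surface whose structure extends over the disk, and is therefore the standard one.
\end{proof}

Fix a sequence $x_1,x_2,\dots$ in which every element of $Q$ occurs infinitely often. It may begin with any prescribed finite sequence. Set
\[
\Sigma_n:=H(x_1)\bs\cdots\bs H(x_n),\qquad\Sigma_\infty:=\bigcup_n\Sigma_n .
\]
We view $\Sigma_n$ as a planar disk with $n$ tubes, with \emph{labels} $x_i$ and oriented meridians $a_i$. Outside any $\Sigma_n$ there are tubes with every label, and arbitrarily many disjoint copies of $O$. We say that these are \emph{far} when they lie outside a $\Sigma_n$ containing everything chosen previously.

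\subsection{Stabilizer subgroups}

For a $Q$-surface $\Sigma$, let $\Gamma(\Sigma)\subset\Modd(\Sigma)$ consist of the mapping classes that lift to automorphisms of the $Q$-structure which are the identity over $\partial\Sigma$. Such a lift is unique. The twist $t_c$ along an admissible curve has a lift supported near $c$. The twist along a neutral curve multiplies by $z$ the holonomy of a curve crossing it once.

Set $\Gamma:=\bigcup_n\Gamma(\Sigma_n)$, and let $N\subset\Gamma$ be the normal subgroup generated by the admissible twists.

\begin{lemma}\label{lem:move}
Two disjoint copies of $O$ in a (possibly closed) $Q$-surface can be exchanged by a structure-preserving diffeomorphism. For every copy of $O$ in $\Sigma_\infty$ and every $x\in Q$, there is an element of $\Gamma$ which is the identity on $O$ and whose lift acts over $O$ by $x$.
\end{lemma}

\begin{proof}
Replace the copies of $O$ by disks. Move the disks by an isotopy, either exchanging them or carrying one of them around a loop of frames with prescribed holonomy. The lift of the isotopy acts over each disk by an element of $Q$. The holonomy of $O$ is central, so every automorphism of the structure over $\partial O$ extends over $O$. Hence we can glue the copies of $O$ back in.
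\end{proof}

\begin{lemma}\label{lem:trans}
Any two admissible curves on $\Sigma_\infty$ are joined by a sequence of admissible curves in which consecutive curves intersect once. In particular, $N$ acts transitively on admissible curves.
\end{lemma}

\begin{proof}
It suffices to join an admissible curve $c$ to any admissible curve $d$ in a far copy of $O$. As $c\cup d$ does not separate, there is a curve $e$ meeting each of them once, and the complement of $c\cup d\cup e$ is connected. Take the arc sum of $e$ with a curve through a far tube, choosing the label so that the result has holonomy in $\langle z\rangle$. If the holonomy is not $1$, take a further arc sum with a far admissible curve. By \eqref{eq:pants} we obtain an admissible curve $e$ meeting $c$ and $d$ once. Finally, $t_ct_e(c)=e$.
\end{proof}

The next lemma adapts Bianchi's factorization of fundamental multitwists and squared twists \cite[Section 2.3]{bia}.

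\begin{lemma}\label{lem:lantern}
Let $a,b,c\subset\Sigma_\infty$ be neutral curves bounding a pair of pants $P$, and suppose that $c$ is adjacent to the unbounded component of $\Sigma_\infty\setminus P$. Then $t_c^{-1}t_at_b\in N$. Moreover, $t_{a_i}^2\in N$ for every meridian $a_i$.
\end{lemma}

\begin{proof}
Let $d$ be an admissible curve in a far copy of $O$, and let $d'$ be its arc sum with $c$ outside $P$. Then $a,b,d,d'$ bound a four-holed sphere containing $c$, with lantern relation
\[
t_at_bt_dt_{d'}=t_ct_yt_{y'} .
\]
The curves $d',y,y'$ have holonomy $1$ by \eqref{eq:pants}. They have odd intersection with a curve dual to $d$, so they are admissible. This proves the first claim.

Now let $a=a_i$, let $b$ be a far meridian, and let $c$ be their arc sum. The complement of $P$ is connected, so $t_a^2=(t_c^{-1}t_at_b)(t_b^{-1}t_at_c)\in N$.
\end{proof}

\begin{lemma}\label{lem:braid}
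If $f\in\Gamma(\Sigma_n)$ permutes the oriented meridians and preserves their labels, then $f\in N$.
\end{lemma}

\begin{proof}
Suppose first that the permutation is trivial. Then $f$ comes from the pure mapping class group of the disk with $2n$ holes, which is generated by twists around one or two holes. By Lemma \ref{lem:lantern}, we can write $f=f'\prod t_{a_i}^{k_i}$ with $f'\in N$. If $z=1$, the meridians are admissible. If $z\ne1$, every $k_i$ is even because $f'^{-1}f\in\Gamma$. In both cases $f\in N$.

It remains to realize in $N$ the transposition of two tubes with the same label, with meridians $a$ and $b$. Choose disjoint disks in the planar part, one containing the two initial feet and one containing the two final feet. Together with the tubes they form a two-holed torus $T$. The $G$-cover is trivial on $T$, because the labels agree. Let $e\subset T$ be a curve meeting $a$ and $b$ once. Replacing $e$ by $t_a(e)$ if necessary, we may assume that it is neutral, and then $t_a(e)$ and $t_b(e)$ are admissible. As in \cite[Section 5.1]{bia}, the braid relations give
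\[
t_et_at_bt_e=t_{t_a(e)}\,t_a^2\,t_{t_b(e)}\in N .
\]
This element, which goes back to Wajnryb \cite{waj}, exchanges $a$ and $b$. It preserves each component of $T\setminus(a\cup b)$, so it respects their orientations.
\end{proof}

\begin{proposition}\label{prop:abelian}
For every $n$, some $\tau\in N$ carries $\Sigma_n$ to a disjoint subsurface. Consequently, $\Gamma/N$ is abelian.
\end{proposition}

\begin{proof}
Choose $n$ far tubes with labels $x_1,\dots,x_n$. Exchange them with the first $n$ tubes by a braid in which the feet move by translations and $\Sigma_n$ moves rigidly. This gives $\tau\in\Gamma$, and $\tau\in N$ by Lemma \ref{lem:braid}. If $f,h\in\Gamma(\Sigma_n)$, then $f$ is congruent modulo $N$ to $\tau f\tau^{-1}$, which commutes with $h$.
\end{proof}

\section{Relations and bordism}\label{sec:bord}

In this section, we compute the stable relations among admissible twists.

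\subsection{Definition and first properties}

\begin{definition}
The group $\hG$ has a generator $[c]$ for every isotopy class of admissible curves on $\Sigma_\infty$, and relations $[a][c][a]^{-1}=[t_a(c)]$. We call $K$ the kernel of the homomorphism $\hG\to\Gamma$ given by $[c]\mapsto t_c$.
\end{definition}

Consider a possibly achiral Lefschetz fibration over the disk, with a $Q$-structure on a regular fiber. The structure extends to the vertical tangent bundle $T^v$, away from the critical points, exactly when all vanishing cycles have holonomy $1$. Indeed, in the local model $(u,v)\mapsto uv$, the vertical vector field $(iu,-iv)$ trivializes $T^v$ over the simply connected set $\C^2\setminus\{0\}$, and is tangent to the vanishing cycle.

\begin{remark}\label{rem:canonical}
Let $\pi\colon V\to P$ be a family of surfaces with Lefschetz singularities, where $\dim P\le3$, and suppose that $T^v$ has a $Q$-structure. Away from the critical locus, the stable bundle $TV-\pi^*TP$ is the complex line bundle $T^v$. The critical locus has codimension $4$, and $\pi_i(SO/U)=0$ for $i=3,4,5$. Hence the complex structure and the $Q$-structure extend to all of $V$, uniquely up to homotopy. We always use these extensions. If $P$ is $D^2$ or $S^2$, its stable framing turns them into structures on $TV$.
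\end{remark}

A word $[c_1]^{\epsilon_1}\cdots[c_r]^{\epsilon_r}$ on $\Sigma_n$ with trivial image in $\Gamma$ defines an achiral Lefschetz fibration over $S^2$, whose fiber is $\Sigma_n$ capped with a disk. By Remark \ref{rem:canonical}, its total space has a class $\beta\in\Omega_4^U(Q)$. The goal of this section is the following.

\begin{theorem}\label{thm:seq}
The class $\beta$ defines an isomorphism $K\to\Omega_4^U(Q)$. Moreover, $\Gamma/N\cong\Omega_3^U(Q)$.
\end{theorem}

\subsection{The cell complex}\label{sec:complex}

Fix an admissible curve $c$ in a copy of $O$, and let $S\subset\Gamma$ be the stabilizer of its isotopy class. Set $M:=B\Gamma$, and obtain $Y_0$ by attaching a $2$-cell to $M$ along $t_c$.

By Whitehead's theorem \cite{white}, $\pi_2(Y_0,M)$ is the free crossed module on this cell. It has generators $y_f$ for $f\in\Gamma$, with boundary $\partial y_f=t_{f(c)}$, and relations
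\[
y_fy_hy_f^{-1}=y_{(\partial y_f)h}.
\]
Since $M$ is aspherical, $\pi_2(Y_0)=\ker\partial$. For each $s\in S$, attach a $3$-cell along $y_sy_1^{-1}\in\pi_2(Y_0)$, and call the result $Y$. This imposes the relations $y_{fs}=y_f$. By Lemma \ref{lem:trans}, $\Gamma/S$ is the set of admissible curves, so
\begin{equation}\label{eq:Y}
\pi_2(Y,M)=\hG,\qquad\pi_2(Y)=K,\qquad\pi_1(Y)=\Gamma/N .
\end{equation}

\begin{remark}\label{rem:torus}
For $s\in S$, the torus in $M$ defined by the commuting pair $(t_c,s)$ extends to a solid torus in $Y$ with meridian $t_c$. Indeed, compressing the torus along the $2$-cell gives the sphere $y_sy_1^{-1}$.
\end{remark}

\subsection{Two infinite loop spaces}

Let $\theta\colon B\to BSO(2)$ classify $Q$-structures on oriented plane bundles. Its fiber is $BQ$, and $\pi_1B=G$. Let $MT\theta$ be the Thom spectrum of the inverse of the universal plane bundle over $B$, and let $M^+$ be the base component of $\Omega^\infty MT\theta$. Capping the fibers with a disk, and subtracting the constant family, the Pontryagin--Thom construction gives a map $\alpha\colon M\to M^+$.

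\begin{theorem}[Galatius--Randal-Williams \cite{grw}, Randal-Williams \cite{rwgc}]\label{thm:grw}
The map $\alpha$ is acyclic, i.e.\ it induces an isomorphism in homology with every local coefficient system on $M^+$.
\end{theorem}

\begin{proof}
We explain how this follows from the cited results. The space $B$ is connected, and $S^2$ has a $Q$-structure. Under these hypotheses, \cite[Theorems A and B]{grw} state that the monoid $\mathcal D$ of connected $\theta$-cobordisms from a fixed circle to itself, containing a standard strip, is homotopy commutative, and that $\Omega B\mathcal D\simeq\Omega^\infty MT\theta$. The equivalence is the Pontryagin--Thom map of \cite{gmtw}.

Take the circle to be the boundary of a disk. Cutting along the strip identifies the components of $\mathcal D$ with the isomorphism classes of blocks, and the product with $\bs$. The component of a block $\Sigma$ is $B\Gamma(\Sigma)$, since the diffeomorphism group of $\Sigma$ and its space of $Q$-structures, relative to the boundary, have contractible components.

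By \cite{rwgc}, the map from a cofinal mapping telescope of a homotopy commutative monoid to its group completion is acyclic. The sequence $H(x_i)$ is cofinal by Lemma \ref{lem:double}, and $M$ is a component of its telescope.
\end{proof}

Whitney sum is an equivalence $BU(1)\times BSU\to BU$, and $SU$-bundles are canonically spin. Hence stable complex bundles with a $Q$-structure are classified by $B\times BSU$. Let $E$ be the base component of $\Omega^\infty(MT\theta\wedge MSU)$. Then
\[
\pi_n(E)=\Omega^U_{n+2}(Q)\qquad(n\ge1).
\]
The unit $\mathbb S\to MSU$ induces a map $M^+\to E$. Using mapping cylinders, we regard this map and $\alpha$ as inclusions.

Consider a family $V\to P$ as in Remark \ref{rem:canonical}, with closed fibers, where $P$ is compact and oriented of dimension $n\in\{2,3\}$, and the fibers over $\partial P$ are smooth. It has a Pontryagin--Thom map $(P,\partial P)\to(E,M^+)$.

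\begin{lemma}\label{lem:relative}
We have $\pi_1(E,M^+)=0$. For $n=2,3$, there is a homomorphism
\[
\kappa\colon H_n(E,M^+)\longrightarrow H_{n-2}(B)
\]
whose composition with the Hurewicz map is an isomorphism $\pi_n(E,M^+)\to H_{n-2}(B)$. For a family with connected critical locus, $\kappa[P,\partial P]$ is the class of the critical locus, up to sign.
\end{lemma}

\begin{proof}
The relative homotopy groups are those of $R:=MT\theta\wedge(MSU/\mathbb S)$. The spectrum $MSU/\mathbb S$ is $3$-connected, with $\pi_4=\Z$ detected by $c_2$. Its $\pi_5$ vanishes, because $\pi_5MSU=0$ and $\pi_4\mathbb S=0$. As $MT\theta$ has its Thom class in degree $-2$, we get
\[
\pi_n(R)\cong H_n(R)\cong H_{n+2}(B\times BSU,B)\cong H_{n-2}(B)\qquad(n\le3),
\]
where the last map is cap product with $c_2$. Define $\kappa$ using the homology suspension $H_n(E,M^+)\to H_n(R)$.

The class of a family maps to $[V,\partial V]\in H_{n+2}(B\times BSU,B)$. The relative class $c_2$ is supported near the critical locus, since elsewhere our bundle is a line bundle. In a normal slice $\C^2$, the stable splitting $T\C^2=T^v\oplus\C$ is given by the gradient of $(u,v)\mapsto uv$, which has a zero of index $\pm1$. Thus $c_2$ is Poincar\'e dual to the critical locus, up to sign.
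\end{proof}

\subsection{Proof of Theorem \ref{thm:seq}}

Set $Y^+:=Y\cup_MM^+$. The inclusion $Y\to Y^+$ is acyclic by Theorem \ref{thm:grw}. The kernel of $\Gamma\to\pi_1M^+$ is perfect with abelian quotient, so it is $[\Gamma,\Gamma]$. This subgroup dies in $\pi_1Y$ by Proposition \ref{prop:abelian}. Therefore $Y\to Y^+$ is an isomorphism on $\pi_1$, and hence a weak equivalence.

Let $L\to D^2$ be the Lefschetz fibration with capped fiber and the single vanishing cycle $c$. Its Pontryagin--Thom map extends $M^+\to E$ over the $2$-cell. A word $\prod y_{f_i}^{\epsilon_i}\in\pi_2(Y_0)$ is represented by a sphere in which some disks map to the $2$-cell and their complement maps to $M$. Its image in $\pi_2(E)$ is obtained by gluing copies of $\pm L$ to the surface bundle over that complement. This is the achiral fibration with vanishing cycles $f_i(c)$ and signs $\epsilon_i$; the constant family that we subtract bounds over $D^3$.

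For $y_sy_1^{-1}$ this fibration is the double of $L$, which bounds. So we can extend over the $3$-cells, and obtain a map $\psi\colon Y^+\to E$ that induces $\beta$ on $\pi_2(Y^+)=K$. In particular, $\beta$ is a well-defined homomorphism. We have a commutative diagram with exact rows:
\[
\begin{array}{ccccccccc}
&&\pi_2(M^+)&\overset{j}{\longrightarrow}&K&\longrightarrow&\pi_2(Y^+,M^+)&\longrightarrow&\pi_1(M^+)\\
&&\big\|&&\big\downarrow{\scriptstyle\beta}&&\big\downarrow{\scriptstyle\psi_*}&&\big\|\\
\pi_3(E,M^+)&\overset{\partial}{\longrightarrow}&\pi_2(M^+)&\longrightarrow&\Omega_4^U(Q)&\longrightarrow&\pi_2(E,M^+)&\longrightarrow&\pi_1(M^+).
\end{array}
\]

\textbf{Step 1: $\psi_*$ is an isomorphism.} The group $\pi_2(Y^+,M^+)$ is generated by the translates of the $2$-cell under $\pi_1M^+=H_1(\Gamma)$. Every element of $\Gamma$ fixes a far admissible curve, so it is conjugate into $S$. Thus $S$ surjects onto $H_1(\Gamma)$, and all translates coincide. By Lemma \ref{lem:relative}, the $2$-cell maps to a generator of $\pi_2(E,M^+)\cong\Z$.

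It follows from the diagram that $\beta$ is onto and that $\ker\beta=j(\operatorname{im}\partial)$. Also, both $\pi_1Y^+$ and $\pi_1E$ are the quotient of $\pi_1M^+$ by $t_c$. This gives $\Gamma/N\cong\Omega_3^U(Q)$.

\textbf{Step 2: $j\partial=0$.} By Lemma \ref{lem:relative}, $\pi_3(E,M^+)\cong H_1(G)$. Given $x\in Q$, Lemma \ref{lem:move} provides an element $s_0$ of some $\Gamma(\Sigma_n)$ which is the identity on the copy of $O$ containing $c$, and whose lift acts there by $x$. With $\tau$ as in Proposition \ref{prop:abelian}, set $s:=s_0\,\tau s_0^{-1}\tau^{-1}$. Then $s$ acts over $O$ as $s_0$ does, and $s\in[\Gamma,\Gamma]$.

Since $s$ is the identity near $c$, it acts fiberwise on $L$. The mapping torus of this action is a family $V\to D^2\times S^1$. Its critical locus is a circle, along which the $G$-cover has holonomy $x^{\pm1}$. Over the boundary torus it is the surface bundle with monodromies $t_c$ and $s$.

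The longitude $s$ is null-homotopic in $M^+$. Attaching a $2$-handle along it turns the solid torus into a ball, and defines an element $\rho_x\in\pi_3(E,M^+)$. The handle maps into $M^+$, so $\kappa(\rho_x)=\pm x$ in $H_1(G)$. Hence the elements $\rho_x$ generate $\pi_3(E,M^+)$.

The sphere $\partial\rho_x$ is obtained from the torus $(t_c,s)$ by surgery on $s$. By Remark \ref{rem:torus}, this torus bounds a solid torus in $Y$ with meridian $t_c$. Together with the same $2$-handle, this solid torus is a ball in $Y^+$ bounded by $\partial\rho_x$. Thus $j\partial\rho_x=0$, and $\beta$ is injective.\qed

\begin{remark}
The exponent sum of an element of $K$ is $c_2$ of its bordism class. In the spin case, Theorem \ref{thm:seq} and Example \ref{ex:spin} say that a stable relation is determined, modulo conjugation relations, by its exponent sum and signature, and that these range over $4\Z\oplus16\Z$. In particular $H_1(\Gamma)\cong\Z/4$, in agreement with \cite{bia}. Rokhlin's theorem is an input to Example \ref{ex:spin}; we do not reprove it.
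\end{remark}

\section{Passing to positive factorizations}\label{sec:pos}

In this section, we deduce the main theorem. A \emph{positive word} is a finite sequence of admissible curves, and $t_w$ is the product of the twists along the curves of $w$. \emph{Hurwitz equivalence} $\sim$ is generated by the moves $a\cdot c\sim t_a(c)\cdot a$. Hurwitz equivalent words define isomorphic Lefschetz fibrations. The following is a standard argument of Ore type; compare \cite{kk,aur1}.

\begin{lemma}\label{lem:ore}
If two positive words $w_0,w_1$ are equal in $\hG$, then $w_0u\sim w_1u$ for some positive word $u$.
\end{lemma}

\begin{proof}
In the monoid of positive words up to Hurwitz equivalence, we have
\begin{equation}\label{eq:ore}
uv=t_u(v)\,u=v\,t_v^{-1}(u).
\end{equation}
Write $w\approx w'$ if $wu=w'u$ for some $u$. By \eqref{eq:ore}, any two elements have a common right multiple, and $\approx$ is a congruence. The quotient monoid is right cancellative by definition. If $vwu=vw'u$, then $t:=t_{wu}=t_{w'u}$, and \eqref{eq:ore} gives $wu\,t^{-1}(v)=w'u\,t^{-1}(v)$. So the quotient is also left cancellative. By Ore's theorem it embeds in a group, in which the relations of $\hG$ hold.
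\end{proof}

Enlarging the fiber enlarges the fundamental group. The next lemma undoes this.

\begin{lemma}\label{lem:kill}
Let $\Sigma$ be a $Q$-surface with $\pi_1\Sigma\to G$ onto, and let $m_1,\dots,m_r\subset\Sigma$ be curves with holonomy in $\langle z\rangle$. Let $\Sigma'$ be the sum of $D(\Sigma)$, two copies $O_1,O_2$ of $O$, and some genus one blocks, each containing a nonseparating curve with holonomy in $\langle z\rangle$. Then there is a positive word $v$ on $\Sigma'$ such that:
\begin{enumerate}
\item the map $\pi_1\Sigma\to\pi_1W(v)$ is onto and kills every $m_j$;
\item if $z=1$, a full rotation of a frame is null-homotopic in $\Fr W(v)$;
\item each curve of $v$ lies in $O_1\cup O_2$, or meets an admissible curve of $O_1$ once.
\end{enumerate}
\end{lemma}

\begin{proof}
Regard each extra genus one block as a tube whose meridian $a$ is the given curve. Dragging one foot along a loop in $D(\Sigma)$ carries a short arc between the feet to an embedded arc with any prescribed $G$-holonomy. So there is a curve $b$, disjoint from $O_1\cup O_2$, that runs once through this tube, misses the other extra tubes, and has holonomy in $\langle z\rangle$.

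Consider all these curves $a$ and $b$, the meridians of $D(\Sigma)$, and the $m_j$. Killing them together with $\pi_1O_1$ and $\pi_1O_2$ leaves a quotient of $\pi_1\Sigma$, by Lemma \ref{lem:double}. Choose dual pairs of curves $d_i,d_i^*\subset O_i$. By \eqref{eq:pants}, each curve in our list becomes admissible after an arc sum with $d_1$, or with both $d_1$ and $d_2$. We choose the arcs so that the result meets $d_1^*$ once.

Let $v$ consist of these arc sums and of $d_1,d_1^*,d_2,d_2^*$. Then (1) and (3) hold. If $z=1$, include also an arc sum of $d_1$ and $d_2$. Now three vanishing cycles bound a pair of pants, and \eqref{eq:pants}, applied to the canonical structure of $W(v)$, gives (2).
\end{proof}

\begin{remark}\label{rem:frame}
Let $X$ be a $4$-manifold containing $W(v)$, with a $Q$-structure for which $\pi_1X\to G$ is an isomorphism. Then $\pi_1\Fr X\to Q$ is an isomorphism. Indeed, the kernel of $\pi_1\Fr X\to\pi_1X$ is generated by the full rotation. This element has order at most $2$, maps to $z$, and is trivial if $z=1$ by (2).
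\end{remark}

If $w_0,w_1$ are positive words on a $Q$-surface with $t_{w_0}=t_{w_1}$, then $W(w_0)$ and $W(w_1)$ have the same boundary, with the same structures. Set
\[
\delta(w_0,w_1):=[W(w_0)\cup-W(w_1)]\in\Omega_4^U(Q).
\]

\begin{theorem}\label{thm:main}
Let $w_0,w_1$ be positive words on a $Q$-surface $\Sigma$, with $t_{w_0}=t_{w_1}$. Then $\delta(w_0,w_1)=0$ if and only if there are a $Q$-surface $\Sigma'\supset\Sigma$ and a positive word $u$ on $\Sigma'$ with $w_0u\sim w_1u$.

In this case, one can take $\Sigma'$ to be obtained from $\Sigma$ by attaching $1$-handles. If the maps $\pi_1\Fr W(w_i)\to Q$ are isomorphisms, one can arrange that the maps $\pi_1\Fr W(w_iu)\to Q$ are isomorphisms too.

Every element of $\Omega_4^U(Q)$ equals $\delta(w_0,w_1)$ for some $\Sigma,w_0,w_1$.
\end{theorem}

\begin{proof}
Gluing the same piece $C$ to $W(w_0)$ and $W(w_1)$ does not change the bordism class of their union: a bordism is obtained by attaching $C\times[0,1]$. In particular, $\delta$ is unchanged if we enlarge or cap the fiber. For any embedding of $\Sigma$ in $\Sigma_\infty$, we therefore have
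\[
\delta(w_0,w_1)=\beta(w_0w_1^{-1}).
\]
If $w_0u\sim w_1u$ on $\Sigma'$, embed $\Sigma'$ in $\Sigma_\infty$. Then $w_0=w_1$ in $\hG$, and $\delta=0$.

Conversely, choose $\Sigma_\infty$ so that it begins with $D(\Sigma)$. If $\delta=0$, then $w_0=w_1$ in $\hG$ by Theorem \ref{thm:seq}. By Lemma \ref{lem:ore}, we have $w_0u\sim w_1u$ on some $\Sigma_n\supset D(\Sigma)$, and this surface is obtained from $\Sigma$ by attaching $1$-handles.

Suppose that $\pi_1\Fr W(w_i)\cong Q$. Set $\Sigma':=\Sigma_n\bs O\bs O$, and replace $u$ by $uv$, with $v$ as in Lemma \ref{lem:kill}. Then $\pi_1W(w_i)\to\pi_1W(w_iuv)$ is onto, and its composition with the map to $G$ is an isomorphism. We conclude by Remark \ref{rem:frame}.

Finally, the conjugation relations allow us to write every element of $K$ as $w_0w_1^{-1}$ with $w_0,w_1$ positive, and $\beta$ is onto.
\end{proof}

Any two Stein fillings of a contact $3$-manifold are deformation equivalent to fibrations $W(w_0)$ and $W(w_1)$ with nonseparating vanishing cycles and the same boundary open book; see the proof of \cite[Theorem 6.1]{aur2}. We identify their boundaries in this way. Attaching $1$-handles to the fiber and adding nonseparating vanishing cycles attaches a Stein cobordism that depends only on the open book and on the added data. Hence Theorem \ref{thm:main} gives the following.

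\begin{corollary}\label{cor:stein}
Let $W_0,W_1$ be Stein fillings of a contact $3$-manifold. Suppose that there are isomorphisms $\pi_1\Fr W_i\cong Q$ inducing the same $Q$-structure on the boundary, and that $W_0\cup-W_1$ is zero in $\Omega_4^U(Q)$. Then there is a Stein cobordism $C$ such that $W_0\cup C$ and $W_1\cup C$ are deformation equivalent, and $\pi_1\Fr(W_i\cup C)\cong Q$.
\end{corollary}

By Example \ref{ex:spin}, the hypotheses hold for simply connected spin fillings with the same Euler characteristic, signature and boundary spin structure.

\section{The case of closed manifolds}\label{sec:closed}

In this section, we close up the fibrations of Theorem \ref{thm:main}. On a closed $Q$-surface, lift each admissible twist by the identity away from its curve. We call a positive word a \emph{positive relation} if the product of these lifts is isotopic to the identity. A positive relation defines a Lefschetz fibration over $S^2$ with a $Q$-structure.

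\begin{lemma}\label{lem:relation}
Every $\Sigma_n$ embeds in a closed $Q$-surface $F$ with the following properties. It is obtained by capping a sum of $\Sigma_n$, two copies $O_1,O_2$ of $O$, and genus one blocks as in Lemma \ref{lem:kill}. Moreover, some curve of $O_1$ occurs in a positive relation on $F$.
\end{lemma}

\begin{proof}
Cap $\Sigma_n$ with a disk $\Delta$, and choose a complex structure on the resulting surface $C$. Let $d$ be large and even. Choose an effective divisor of degree $2d$ inside $\Delta$, with one double point and all other points simple. Write it as the zero divisor of a section $s_0$ of $A^{2}$, choosing the line bundle $A$ so that the associated double cover is trivial over $\Sigma_n$. For a general section $s_1$ of $A^2$, the curves
\[
F_t:=\{y\in A\mid y^2=s_0+ts_1\},\qquad t\in\C,
\]
form a Lefschetz fibration with irreducible fibers. Set $F:=F_t$ for a small $t\ne0$. It is the union of two copies of $\Sigma_n$ and of the preimage $F_\Delta$ of $\Delta$, which has genus $d-1$.

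The relative canonical bundle is pulled back from $K_C\otimes A$, which has even degree. A square root of this bundle gives a spin structure on $T^v$. On the first copy of $\Sigma_n$, the given $Q$-structure differs from this spin structure by a principal $Q$-bundle, which extends over $C$. Twisting by its pull-back, we get a $Q$-structure on $T^v$ that extends the given one. In particular, all vanishing cycles are admissible.

After the base change $t=\zeta^{-2}$, the family and its map to $C$ extend smoothly over $\zeta=0$. After a further double base change, so does the spin structure. Hence the fourth power of the monodromy word is a positive relation.

The $G$-cover is trivial on $F_\Delta$, and the vanishing cycle at $t=0$ is a nonseparating curve of $F_\Delta$, even after capping its boundary. By the classification of spin surfaces, $F_\Delta$ splits into genus one summands, two of which are copies $O_1,O_2$ of $O$, with the vanishing cycle in $O_1$. The meridians of the second copy of $\Sigma_n$ have trivial $G$-holonomy, so $F$ has the required form.
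\end{proof}

Consider a symplectic Lefschetz pencil on a closed manifold $X$, with $b\ge1$ base points and irreducible fibers of genus $g$. The complement of a tubular neighborhood of a smooth fiber is a fibration $W(w)$, whose fiber $\Sigma$ has genus $g$ and boundary components $\partial_1,\dots,\partial_b$. Here $t_w=t_{\partial_1}\cdots t_{\partial_b}$. A $Q$-structure on $X$ makes $\Sigma$ a $Q$-surface, which we call the \emph{page} of the pencil.

\begin{theorem}\label{thm:closed}
Let $X_0,X_1$ be closed symplectic $4$-manifolds with pencils as above, and with isomorphisms $\pi_1\Fr X_i\cong Q$ sending the full rotation to $z$. Suppose that their pages are isomorphic $Q$-surfaces, and that $[X_0]=[X_1]$ in $\Omega_4^U(Q)$.

Then there is a closed symplectic $4$-manifold $Z$ containing a symplectic surface, such that the symplectic sums of $Z$ with $X_0$ and with $X_1$, along this surface and a smooth fiber, carry isomorphic Lefschetz fibrations over $S^2$. Their common total space $X$ satisfies $\pi_1\Fr X\cong Q$.
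\end{theorem}

\begin{proof}
Identify both pages with $\Sigma$, and let $w_0,w_1$ be the monodromy words. The manifolds $X_i$ are obtained from the $W(w_i)$ by gluing in the same disk bundle, with the same almost complex structure. The $Q$-structure on this bundle is determined by its restriction to the boundary. Hence $\delta(w_0,w_1)=[X_0]-[X_1]=0$.

As in the proof of Theorem \ref{thm:main}, we have $w_0u\sim w_1u$ on some $\Sigma_n\supset D(\Sigma)$. By Lemma \ref{lem:trans}, after increasing $n$ we may assume that all curves of $w_0u$ are in the $\Gamma(\Sigma_n)$-orbit of a curve lying in a copy of $O$ in $\Sigma_n$.

Let $F$ be given by Lemma \ref{lem:relation}. The set of curves on $F$ that occur in positive relations is invariant under structure-preserving diffeomorphisms. It contains a curve of $O_1$, hence all admissible curves of $O_1$, and all admissible curves meeting one of them once. By Lemma \ref{lem:move}, it also contains the admissible curves of $O_2$ and the curves of $w_0u$.

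Let $v$ be the word given by Lemma \ref{lem:kill} for the curves $m_j=\partial_j$, which are null-homotopic in $X_i$. We have shown that every curve of $w_0uv$ occurs in a positive relation. By cyclic permutation, the inverse of its lifted twist is given by a positive word. So there is a positive word $r$ such that $w_0uvr$ is a positive relation, and $w_1uvr$ is Hurwitz equivalent to it.

Let $X$ be the total space of the resulting fibration over $S^2$. By Lemma \ref{lem:kill}, $\pi_1X$ is a quotient of
\[
\pi_1\Sigma\big/\langle\!\langle w_0,\partial_1,\dots,\partial_b\rangle\!\rangle=\pi_1X_0=G .
\]
As $X$ has a $Q$-structure extending that of $\Sigma$, we get $\pi_1X\cong G$. Then $\pi_1\Fr X\cong Q$ by Remark \ref{rem:frame}.

Finally, let $Z$ be the Lefschetz fibration over $S^2$ with fiber $F$ and monodromy $\partial_1\cdots\partial_b\,uvr$, with the first $b$ critical points in a single fiber. This fiber has a component of genus $g$ and square $-b$, with tubular neighborhood $W(\partial_1\cdots\partial_b)$. By Gompf's construction \cite[Section 10.2]{gs}, $Z$ has a symplectic form for which all components of fibers are symplectic, and we may rescale it to match areas. Replacing $W(\partial_1\cdots\partial_b)$ by $W(w_i)$ is a monodromy substitution, as in \cite{gm}. It yields $X$, and it is the sum of $Z$ with $X_i$.
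\end{proof}

\begin{corollary}\label{cor:spin}
Let $X_0,X_1$ be closed, simply connected, spin, integral symplectic $4$-manifolds with the same $(c_1^2,\,c_2,\,c_1\cdot[\omega],\,[\omega]^2)$. Then the conclusion of Theorem \ref{thm:closed} holds, with $X$ simply connected and spin.
\end{corollary}

\begin{proof}
Here $Q=\langle z\rangle=\Z/2$, and $[X_0]=[X_1]$ by Example \ref{ex:spin}. By Donaldson \cite{don} and Smith \cite{smith}, the two manifolds have pencils of the same large degree with irreducible fibers. These have the same genus and the same number $b\ge2$ of base points.

Along a boundary component of the page, both the tangent vector and the lift of a constant vector on the base rotate once, inside a ball around a base point. So the boundary components have holonomy $1$. By \eqref{eq:pants}, sliding a curve over a boundary component changes its holonomy. Each page therefore has a geometric symplectic basis of neutral curves, and the pages are isomorphic.
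\end{proof}

\subsection{Spin fibrations of fixed genus}\label{sec:fixed}

We end with the direct analogue of Auroux's theorem for the groups studied in \cite{bia}. Let $\phi$ be an even spin structure on a surface $\Sigma$ of genus $g$ with one boundary component $\partial$. By a \emph{$\phi$-fibration} we mean a Lefschetz fibration over $S^2$, with a section of square $-k<0$, given by a positive admissible word $w$ on $\Sigma$ with $t_w=t_\partial^k$.

\begin{theorem}\label{thm:fixed}
Let $g\ge9$, and suppose that $\phi$-fibrations exist. There is a $\phi$-fibration $U$ with the following property. Any two $\phi$-fibrations with the same Euler characteristic, the same signature and sections of the same square become isomorphic after fiber sum with sufficiently many copies of $U$.
\end{theorem}

\begin{proof}
The group $\Gamma_g:=\Gamma(\Sigma)$ is generated by finitely many admissible twists, and acts transitively on admissible curves \cite[Sections 2.4 and 5.2]{bia}. Define $\hG_g$, $K_g$ and $Y_g$ as in Section \ref{sec:bord}, with $\Sigma$ in place of $\Sigma_\infty$. Then $Y_g$ is simply connected, and so is $Y$ by Example \ref{ex:spin}. By \eqref{eq:Y}, we have $K_g=H_2(Y_g)$ and $K=H_2(Y)$.

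We claim that $K_g\to K$ is injective. An element of the kernel has exponent sum zero, so it comes from some $h\in H_2(\Gamma_g)$. By homological stability for spin mapping class groups in degrees $i$ with $5i\le2g-7$ \cite{rwspin}, we have $H_2(\Gamma_g)\cong H_2(\Gamma)=H_2(M^+)$. The group $\pi_1M^+$ is cyclic, generated by $t_c$, so $h$ is the Hurewicz image of some $y\in\pi_2(M^+)$. Then $j(y)=0$. But $j$ is injective, because $\pi_3(E,M^+)=H_1(G)=0$. Hence $h=0$, which proves the claim.

Let $w_0,w_1$ be the words of the two fibrations. They have the same length, and the same signature by Novikov additivity. So $\delta(w_0,w_1)=0$ by Example \ref{ex:spin}, and $w_0=w_1$ in $\hG_g$. The proof of Lemma \ref{lem:ore} gives $w_0u\sim w_1u$ for a positive word $u$ on $\Sigma$ itself.

Let $U$ be a product of conjugates of one $\phi$-fibration, chosen so that its twists generate $\Gamma_g$. As $t_U$ is central, $U$ commutes with all words up to Hurwitz equivalence, and is Hurwitz equivalent to its cyclic permutations and to its $\Gamma_g$-conjugates \cite[Lemma 5]{aur1}. Thus $U$ can be made to begin with any admissible curve. If $n$ is at least the length of $u$, it follows that $U^n\sim uu'$ for some positive word $u'$. Therefore $w_0U^n\sim w_1U^n$.
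\end{proof}

\begin{thebibliography}{99}
\bibitem{aur1} D. Auroux, \emph{A stable classification of Lefschetz fibrations}, Geom. Topol. \textbf{9} (2005), 203--217.
\bibitem{aur2} D. Auroux, \emph{Factorizations in $SL(2,\Z)$ and simple examples of inequivalent Stein fillings}, J. Symplectic Geom. \textbf{13} (2015); arXiv:1311.0847.
\bibitem{bia} F. Bianchi, \emph{A presentation of the even spin mapping class group}, arXiv:2601.00420.
\bibitem{cs} A. Calderon and N. Salter, \emph{Higher spin mapping class groups and strata of Abelian differentials over Teichm\"uller space}, Adv. Math. \textbf{389} (2021).
\bibitem{don} S. K. Donaldson, \emph{Lefschetz pencils on symplectic manifolds}, J. Differential Geom. \textbf{53} (1999).
\bibitem{eg} J. Ebert and J. Giansiracusa, \emph{Pontrjagin--Thom maps and the homology of the moduli stack of stable curves}, Math. Ann. \textbf{349} (2011).
\bibitem{ehkt} H. Endo, I. Hasegawa, S. Kamada and K. Tanaka, \emph{Charts, signatures, and stabilizations of Lefschetz fibrations}, arXiv:1403.7946.
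\bibitem{gmtw} S. Galatius, I. Madsen, U. Tillmann and M. Weiss, \emph{The homotopy type of the cobordism category}, Acta Math. \textbf{202} (2009).
\bibitem{grw} S. Galatius and O. Randal-Williams, \emph{Monoids of moduli spaces of manifolds}, Geom. Topol. \textbf{14} (2010); arXiv:0905.2855.
\bibitem{gm} D. Gay and T. Mark, \emph{Convex plumbings and Lefschetz fibrations}, J. Symplectic Geom. \textbf{11} (2013).
\bibitem{ger} S. Gervais, \emph{Presentation and central extensions of mapping class groups}, Trans. Amer. Math. Soc. \textbf{348} (1996).
\bibitem{gs} R. Gompf and A. Stipsicz, \emph{$4$-manifolds and Kirby calculus}, Grad. Stud. Math. 20, Amer. Math. Soc., 1999.
\bibitem{ham} U. Hamenst\"adt, \emph{Generating the spin mapping class group by Dehn twists}, Ann. H. Lebesgue \textbf{4} (2021).
\bibitem{kk} V. Kharlamov and V. Kulikov, \emph{On braid monodromy factorizations}, Izv. Math. \textbf{67} (2003).
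\bibitem{kreck} M. Kreck, \emph{Surgery and duality}, Ann. of Math. \textbf{149} (1999).
\bibitem{rwgc} O. Randal-Williams, \emph{``Group-completion'', local coefficient systems and perfection}, Q. J. Math. \textbf{64} (2013).
\bibitem{rwspin} O. Randal-Williams, \emph{Homology of the moduli spaces and mapping class groups of framed, $r$-Spin and Pin surfaces}, J. Topol. \textbf{7} (2014); arXiv:1001.5366.
\bibitem{salt} N. Salter, \emph{Monodromy and vanishing cycles in toric surfaces}, Invent. Math. \textbf{216} (2019).
\bibitem{smith} I. Smith, \emph{Lefschetz pencils and divisors in moduli space}, Geom. Topol. \textbf{5} (2001).
\bibitem{stip} A. Stipsicz, \emph{Spin structures on Lefschetz fibrations}, Bull. London Math. Soc. \textbf{33} (2001).
\bibitem{stong} R. Stong, \emph{Notes on cobordism theory}, Princeton Univ. Press, 1968.
\bibitem{waj} B. Wajnryb, \emph{An elementary approach to the mapping class group of a surface}, Geom. Topol. \textbf{3} (1999).
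\bibitem{white} J. H. C. Whitehead, \emph{Combinatorial homotopy II}, Bull. Amer. Math. Soc. \textbf{55} (1949).
\end{thebibliography}

\end{document}
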